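\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Kl}{Kl}\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\E{\mathbb E}
\def\A{\mathbb A}\def\PP{\mathbb P}\def\N{\mathrm N}\def\eps{\varepsilon}
\def\cO{\mathcal O}\def\cB{\mathcal B}\def\cX{\mathcal X}\def\cK{\mathcal K}
\def\cG{\mathcal G}\def\cQ{\mathcal Q}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fd{\mathfrak d}
\def\ff{\mathfrak f}\def\fl{\mathfrak l}\def\fm{\mathfrak m}\def\fn{\mathfrak n}
\def\fp{\mathfrak p}\def\fr{\mathfrak r}

\begin{document}
\title[Non-vanishing of Hecke $L$-functions]{Non-vanishing beyond one half: Hecke $L$-functions over any number field}
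\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Over any number field, we prove unconditionally that more than half of the Hecke $L$-functions of a given large prime conductor are non-zero at the central point. The proof combines a bound for bilinear forms with Kloosterman sums with an argument from critical multiplicative chaos. As an application we get a positive proportion of simultaneous non-vanishing in wide families of every width $m\ge2$.
\end{abstract}
\maketitle

\section{Introduction}
A conjecture going back to Chowla predicts that $L(\chi,1/2)\ne0$ for every primitive Dirichlet character $\chi$. A positive proportion of non-vanishing for a single large modulus was first obtained by Balasubramanian--Murty \cite{BM}, and Iwaniec--Sarnak \cite{IS} reached $1/3$. For prime moduli Khan--Mili\'cevi\'c--Ngo \cite{KMN} obtained $5/13$. Durkan--Pearce-Crump \cite{DP} recently extended this to squarefree moduli, and got $2/5$ for moduli of a special shape. For ray class characters of an imaginary quadratic field, Ye--Zhuang \cite{YZ} proved the proportion $1/3$ and asked what can be said over general number fields.

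The generalized Riemann hypothesis gives the proportion $1/2$ through the one-level density (see \cite{HR}, and \cite{GZ} for $\Q(i)$). The results of Pratt \cite{Pr} and Drappeau--Pratt--Radziwi\l\l{} \cite{DPR} go beyond $1/2$, but average over the modulus. In this paper we pass $1/2$ for each large prime modulus, over every number field, with no unproved hypothesis.

\subsection{Mollifiers and the proportion one half}
Let $X=LM$ be the central value times a mollifier of length $q^\theta$, where $q$ is the norm of the modulus. The two-piece mollifier of Michel--VanderKam \cite{MV} amounts to working with $\Re X$. It gives the proportion $2\theta/(1+2\theta)$ once the averages of $|X|^2$ and $X^2$ are known. The first is classical for $\theta<1/2$. The second is what limits \cite{KMN,DP}, and our first step is to evaluate it for all $\theta<1/2$. This gives the proportion $1/2$.

If the proportion were exactly $1/2$, then $\frac12\Re X$ would be close in mean square to the indicator function of the non-vanishing set. We rule this out by testing against $LM'$, where $M'$ is slightly longer than $q^{1/2}$. Over $\Q$, second moments of this length were computed by Bui--Pratt--Robles--Zaharescu \cite{BPRZ} using Kloosterman fractions. We do not compute the second moment of $LM'$. Instead we remove from $L$ the terms of norm near $q^{1/2}$, and show that their contribution is small in $L^1$.

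\subsection{Hecke characters and wide families}
Let $K$ be a number field of degree $d$, with ring of integers $\cO$, different $\fd$ and class number $h$. Let $\fp$ be a prime ideal, and put $q=\N\fp$, $\F=\cO/\fp$ and $T=(K\otimes\R)^\times/\R_{>0}$. We denote by $\cX_\fp$ the group of unitary characters $\chi$ of the fractional ideals prime to $\fp$ which satisfy
$$\chi((z))\chi_\infty(z)\chi_\fp(z)=1\qquad(z\in K^\times\text{ prime to }\fp)$$
for some characters $\chi_\infty\in\widehat T$ and $\chi_\fp\in\widehat{\F^\times}$. We call $\chi$ \emph{primitive} if $\chi_\fp\neq1$.

A \emph{window} is a non-empty, relatively compact, open set $\Omega\subset\widehat T$ whose boundary has measure zero. Let $\cX^*_\fp(\Omega)$ be the set of primitive $\chi$ with $\chi_\infty\in\Omega$. It has $\asymp q$ elements. For $K=\Q$ we get the primitive Dirichlet characters modulo $q$, of one or both parities. For $K$ imaginary quadratic and $\Omega=\{1\}$ we get the primitive ray class characters. Following Nordentoft \cite{No}, we define the \emph{wide family}
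$$\mathbf{Wide}^*(\fp,\Omega,m;\chi):=\{(\chi_1,\dots,\chi_m)\in\cX_\fp^*(\Omega)^m:\chi_1\cdots\chi_m=\chi\}.$$
As pointed out in \cite{No}, $50\%$ is the threshold above which individual non-vanishing implies simultaneous non-vanishing in such families for combinatorial reasons.

\subsection{Statement of results}
\begin{thm}\label{main}
For every number field $K$ there is $c=c(K)>0$ with the following property. For every unitary Hecke character $\psi$ of $K$ and every window $\Omega$,
$$\liminf_{q\to\infty}\frac{\#\{\chi\in\cX^*_\fp(\Omega):L(\psi\chi,1/2)\ne0\}}{\#\cX^*_\fp(\Omega)}\ \ge\ \frac12+c.$$
\end{thm}
\begin{remark}
Taking for $\psi$ an imaginary power of the norm gives the same result at any fixed point of the critical line. The constant $c$ is very small and we have not computed it, so the theorem remains far from Chowla's conjecture. If $\cO^\times$ is infinite there may be very few characters of finite order modulo $\fp$, and we make no claim about that subfamily.
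\end{remark}
\begin{thm}\label{wide}
Let $m\ge2$, let $\psi_1,\dots,\psi_m$ be unitary Hecke characters, let $\Omega$ be a window, and let $\mathcal C$ be a compact subset of $\{\tau_1\cdots\tau_m:\tau_i\in\Omega\}$. For $q$ large enough we have, uniformly in $\chi\in\cX_\fp$ with $\chi_\infty\in\mathcal C$,
$$\#\{(\chi_i)_i\in\mathbf{Wide}^*(\fp,\Omega,m;\chi):L(\psi_1\chi_1,1/2)\cdots L(\psi_m\chi_m,1/2)\neq0\}\gg q^{m-1}.$$
\end{thm}
This is a positive proportion of the family. For $K=\Q$, $m\geq3$ and fixed twists, the lower bound in \cite{No} is $q^{5m/6-1-\eps}$.

The average of $X^2$ rests on the following estimate. Let $e$ be a non-trivial additive character of $\F$ and put $\Kl(z)=\sum_{y\in\F^\times}e(y+z/y)$. Let $\cB(N)$ be the set of non-zero elements of $\cO$ whose conjugates all have absolute value at most $N^{1/d}$.
\begin{thm}\label{bil}
For $0<\kappa<1$ there is $\delta=\delta(\kappa,d)>0$ such that, for all $x\in\F^\times$ and all complex coefficients,
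$$\sum_{\nu,\mu\in\cB(q^{1-\kappa})}\alpha_\nu\beta_\mu\Kl(x\nu/\mu)\ll_{K,\kappa}q^{1-\delta}\|\alpha\|_2\|\beta\|_2.$$
\end{thm}
Plancherel gives this with $\delta=0$. Traces have been used for the kernel $\Kl(\nu\mu)$, which is tied to $\mathrm{SL}_2$, by Pascadi \cite{Pa} and Blomer--Pascadi \cite{BP}. Our kernel is invariant under dilations, so one large singular value produces many. We play this against a bound for a high trace, in the spirit of Sarnak--Xue \cite{SX}.

\section{Bilinear forms over the residue field}
Throughout, $q$ is large and $\ell=\log q$. Implied constants may depend on $K$, and on $\eps$ and $A$, which are arbitrarily small and arbitrarily large respectively. Fix integral representatives of the ideal classes, and a compact set $T_0\subset T$ with $\cO^\times T_0=T$. An element of $K^\times$ is \emph{balanced} if its image lies in $T_0$. Let $\varpi$ be a balanced generator of $\fp\fc^{-1}$, where $\fc$ is one of the representatives. From now on we take
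$$e(\nu)=\exp(2\pi i\operatorname{Tr}(\nu/\varpi)),\qquad\nu\in\cO,$$
which loses nothing in Theorem \ref{bil}. Then
\begin{equation}\label{flat}e(s\nu)=1+O(|s|(N/q)^{1/d})\qquad(s\in\Z,\ \nu\in\cB(N)).\end{equation}
We will use freely that $\#\cB(N)\asymp N$, that $\cB(N)$ contains $O(N/q)$ elements of $\fp$, that it injects into $\F^\times$ if $2^dN<q$, and that each of its elements has $O(N^\eps)$ divisors in $\cB(N)$.

\subsection{A complete sum}
\begin{prop}\label{complete}
Let $n\ge2$, let $s_1,\dots,s_n\in\F$ be distinct, and let $b_1,\dots,b_n\in\F^\times$. With indices modulo $n$, put
$$V=\prod_{i=1}^n(\PP^1\setminus\{s_{i-1},s_i\}),\qquad z_i(x)=b_i\Big(\frac1{x_i-s_i}-\frac1{x_{i+1}-s_i}\Big).$$
Then $\sum_{x\in V(\F)}\prod_i\Kl(z_i(x))\ll_nq^n$.
\end{prop}
\begin{proof}
Write $\mathbf Q$ for the constant $l$-adic sheaf. Let $\cK$ be the sheaf on $\A^1$ with trace function $-\Kl$, obtained by pushing forward the Artin--Schreier sheaf of $y+z/y$. By \cite[Theorem 4.1.1 and \S7.4]{Ka}, it is lisse of rank $2$ and pure of weight $1$ on $\mathbb G_m$, and totally wild at $\infty$ with Swan conductor $1$. At $0$ it is a middle extension with a single unipotent block, and on the henselization there is an exact sequence
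\begin{equation}\label{dev}0\to\mathbf Q\to\cK\to\mathbf Q(-1)\to\mathbf Q_{\{0\}}(-1)\to0.\end{equation}
Call a sheaf \emph{clean} for an open immersion $j$ if $j_!=Rj_*$ on it.

\emph{Step 1: two clean sheaves.} Being totally wild, $\cK$ is clean for $\A^1\subset\PP^1$. Its Euler characteristic on $\A^1$ is $0$ and $H^0_c=H^2_c=0$, so $H^*_c(\A^1,\cK)=H^*(\A^1,\cK)=0$.

The sheaf $\cK(y-y')$ is clean for $\A^2\subset(\PP^1)^2$. Away from $(\infty,\infty)$ this follows from smooth base change along $y-y'$. So the cone of $j_!\to Rj_*$ is supported at one point. It has no global cohomology, because $H^*_c$ and $H^*$ of $\A^2$ with coefficients in $\cK(y-y')$ both vanish. Hence the cone is zero.

\emph{Step 2: the boundary.} Let $\cG=\bigotimes_iz_i^*\cK$, let $j:V\to(\PP^1)^n$ be the inclusion, and let $P$ be a geometric point outside $V$. We claim that $(Rj_*\cG)_P=0$ unless $P=(s_i,\dots,s_i)$ for some $i$, and that in that case its cohomology has weights at most $2n$.

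View $i$ as the edge joining $x_i$ to $x_{i+1}$ in a cycle. Call it \emph{wild} if $x_i=s_i$ or $x_{i+1}=s_i$ at $P$. At least one edge is wild. If $i$ is not wild, then $z_i$ is regular at $P$ with zero set $D_i=\{x_i=x_{i+1}\}$. Apply \eqref{dev} to each such edge with $P\in D_i$. Then, locally at $P$ and up to lisse factors, $\cG$ is an iterated extension of shifts of the sheaves
$$\Big(\bigotimes_{i\text{ wild}}z_i^*\cK\Big)\Big|_{V\cap D_I}(-r),\qquad D_I=\bigcap_{i\in I}D_i\ni P,\quad 0\le r\le n-1,$$
where $I$ is a set of edges which are not wild. The coordinates on $D_I\cong(\PP^1)^{n-|I|}$ are the vertices of the cycle obtained by contracting $I$.

Suppose $|I|\le n-2$. Then each remaining edge has two distinct ends. Assign to a wild edge $i$ those of its ends which equal $s_i$ at $P$. No vertex is assigned twice, since the $s_i$ are distinct. If one end is assigned to $i$, consider the map $z_i$ to $\PP^1$; it has a simple pole in that coordinate. If both ends are assigned, consider the map $(b_i/(x_i-s_i),b_i/(x_{i+1}-s_i))$ to $(\PP^1)^2$. The product of these maps is smooth at $P$ on $D_I$, and $V\cap D_I$ is locally the preimage of the product of the affine parts. Our sheaf is the pull-back of an external product of the sheaves of Step 1. By smooth base change and the K\"unneth formula, it is clean at $P$.

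Suppose $|I|=n-1$. Then there is just one wild edge $i$, the curve $D_I$ is the diagonal, and $P=(s_i,\dots,s_i)$. On the diagonal $z_i=0$, so our sheaf is $\mathbf Q(-r)$. The stalk of $Rj_*$ has cohomology $\mathbf Q(-r)$ and $\mathbf Q(-r-1)$. This proves the claim.

\emph{Step 3: weights.} The sheaf $\cG$ has weights at most $n$. For $k\le n$, the group $H^k_c(V,\cG)$ therefore has weights at most $2n$ by Deligne \cite[3.3.1]{De}. For $k>n$ we have $H^k(V,\cG)=0$, as $V$ is affine. So $H_c^k(V,\cG)$ is a quotient of the cohomology of $Rj_*\cG$ on the boundary, and again has weights at most $2n$. Up to a shift, these groups are those of the exponential sum in $2n$ variables obtained by opening the Kloosterman sums. Their total dimension is $O_n(1)$ by \cite[Theorem 12]{Ka2}, and the trace formula finishes the proof.
\end{proof}

\subsection{Traces and singular values}
Distinct $s_i$ are enough for us, by an argument of Pisier \cite{Pi}.
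\begin{lemma}\label{pis}
Let $n$ be even and let $A_1,\dots,A_S$ be Hermitian $q\times q$ matrices of norm at most $1$. Suppose that $\tr(A_{s_1}\cdots A_{s_n})\ll_n1$ whenever the $s_i$ are distinct. Then $R=S^{-1}\sum_sA_s$ satisfies $\tr R^n\ll_n1+qS^{-n/2}$.
\end{lemma}
\begin{proof}
Put $\rho=(\tr R^n)^{1/n}$. By M\"obius inversion on the partitions of $\{1,\dots,n\}$, the sum of $S^{-n}\tr(A_{s_1}\cdots A_{s_n})$ over distinct indices is a linear combination of the sums over indices which are constant on the blocks of a partition. The partition into singletons contributes $\rho^n$. If $k\geq2$ positions lie in larger blocks, there are at most $k/2$ such blocks, and H\"older's inequality for Schatten norms bounds the sum by $\rho^{n-k}(q^{1/n}S^{-1/2})^k$. Hence $\rho\ll1+q^{1/n}S^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bil}]
On functions on $\F$, let $F$ be the unitary Fourier transform, $J$ the permutation $y\mapsto1/y$ fixing $0$, and $E_s$ multiplication by $e(s\,\cdot)$. For a suitable dilation $D$, the unitary operator $U=FJFJD$ has kernel $(1+\Kl(x\nu/\mu))/q$ for $\mu\ne0$. The constant $1$ contributes $O(q^{-\kappa})$ to the norm on $\cB(q^{1-\kappa})$. So it suffices to show that $\lambda=|\langle U\beta,\alpha\rangle|\ll q^{-\delta}$ for unit vectors $\alpha,\beta$ supported there.

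We first claim that for distinct $s_i$ and non-zero $b_i$,
\begin{equation}\label{word}\tr\prod_{i=1}^nE_{s_i}UE_{b_i}U^*E_{s_i}^*\ll_n1.\end{equation}
After conjugation by $F$ (and possibly a change of sign of the $s_i$), the $i$th factor has kernel
$$q^{-1}\big(1+\Kl(b_i'(J(y-s_i)-J(y'-s_i)))\big),\qquad b_i'\neq0.$$
Compare it with the operator on $\PP^1(\F)$ whose kernel is $q^{-1}\Kl(b'_i/(y-s_i)-b'_i/(y'-s_i))$ for $y,y'\ne s_i$, and zero otherwise. Both have norm at most $1$, and their difference has rank at most $5$. Replacing the factors one at a time changes the trace by $O(n)$, so \eqref{word} follows from Proposition \ref{complete}.

Put $S=\lfloor q^{\kappa/4d}\rfloor$, fix an even $n\ge8d/\kappa$, and let
$$E=\frac1S\sum_{s=1}^SE_s,\qquad A_s=E_sU(E^*E-S^{-1})U^*E_s^*,\qquad R=\frac1S\sum_{s=1}^S A_s.$$
The integers $1,\dots,S$ are distinct modulo $\fp$. So $E^*E-S^{-1}$ is a combination of the $E_b$ with $b\ne0$, with non-negative coefficients of sum at most $1$. By \eqref{word} and Lemma \ref{pis} we get $\tr R^n\ll1$.

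For a rational prime $r\in[S,2S]$, let $\alpha_r,\beta_r$ be the dilates defined by $\alpha_r(r\nu)=\alpha_\nu$ and $\beta_r(r\mu)=\beta_\mu$. Then $|\langle U\beta_r,\alpha_r\rangle|=\lambda$. By \eqref{flat}, $E$ is multiplication by $1+o(1)$ on their supports. Hence $\alpha_r=E^*v_r$ for a vector $v_r$ with the same support and $\|v_r\|\le2$. By convexity,
$$\langle(R+S^{-1})v_r,v_r\rangle=\frac1S\sum_s\|EU^*E_s^*v_r\|^2\ge\|EU^*\alpha_r\|^2\ge\lambda^2/4.$$
Put $\tilde v_r=v_r/\|v_r\|$. A non-zero element of $\cO$ of norm less than $q$ is divisible by $O(1)$ of the primes $r$, so the supports of the $\tilde v_r$ have bounded overlap. By Jensen's inequality,
$$\frac S{\log S}\max\Big(0,\frac{\lambda^2}{16}-\frac1S\Big)^n\ll\sum_r\langle R^n\tilde v_r,\tilde v_r\rangle\ll\tr R^n\ll1.$$
Thus $\lambda\ll S^{-1/3n}$.
\end{proof}

\subsection{Two elementary estimates}
\begin{lemma}\label{tri}
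Let $0<\kappa\le1/200$, $H\le q^{1/2-4\kappa}$ and $q^{1/2-\kappa}\ll M\ll q^{1/2+\kappa}$. Let $\gamma$ be supported on $\cB(q^{1-3\kappa})$, let $\alpha$ be supported on $\cB(H)$, and let $\beta$ be supported on elements of $\cB(M)$ of norm $\gg M$. Assume $|\alpha_\nu|\le H^{-1/2}$ and $|\beta_\mu|\le M^{-1/2}$. Then for $\rho\in\F^\times$,
$$\Sigma:=q^{-1/2}\sum_{x,\nu,\mu}\gamma_x\alpha_\nu\beta_\mu e(\rho x\nu/\mu)\ll\ell^{O(1)}\|\gamma\|_2.$$
If $\rho=v/v'$ with $v,v'\in\cB(q^{\kappa/10})$, then $\Sigma\ll q^{-\delta}\|\gamma\|_2$ for some $\delta=\delta(\kappa,d)>0$.
\end{lemma}
\begin{proof}
Let $1\le S\le q^{\kappa/2d}$ be an integer. By \eqref{flat}, the function $4|S^{-1}\sum_{s\le S}e(sx)|^2$ is at least $1$ on the support of $\gamma$. Cauchy--Schwarz and summation over all $x\in\F$ give
$$|\Sigma|^2\ll\frac{\|\gamma\|_2^2}{HMS}\sum_{|s|<S}\#\{(\nu,\nu',\mu,\mu'):\rho(\nu/\mu-\nu'/\mu')\equiv s \bmod\fp\}.$$
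For $s=0$ the congruence forces $\nu\mu'=\nu'\mu$, which has $O(HM\ell^{O(1)})$ solutions. Taking $S=1$ gives the first bound.

For the second, take $S=\lfloor q^{\kappa/2d}\rfloor$. Let $s\ne0$ and $n=sv'$. Then $z=n\mu\mu'-v(\nu\mu'-\nu'\mu)$ lies in $\fp$ and takes $O(q^{13\kappa/5})$ values. Moreover
$$(n\mu-v\nu)(n\mu'+v\nu')=nz-v^2\nu\nu',$$
and comparing norms shows that neither factor on the left is zero. So $z,\nu,\nu'$ determine $\mu,\mu'$ up to $O(q^\eps)$ choices. The count is therefore $\ll H^2q^{13\kappa/5+\eps}\ll HMq^{-\kappa/3}$.
\end{proof}

The counting argument in the next lemma goes back to Heath-Brown \cite{HB}.
\begin{lemma}\label{inv}
Let $q^{1/2}\le M\le q^{2/3}$, $x\in\F^\times$ and $|\beta_\mu|,|\beta'_\mu|\le1$. Then
$$\sum_{\mu,\mu'\in\cB(M)}\beta_\mu\beta'_{\mu'}e\Big(\frac{x}{\mu\mu'}\Big)\ll M^{15/8+\eps}.$$
\end{lemma}
\begin{proof}
Let $r(y)$ be the number of solutions of $1/\mu+1/\mu'\equiv y$ in $\cB(M)$, and let $\mathcal E=\sum_yr(y)^2$. Note that $\cB(M)=-\cB(M)$. By Cauchy--Schwarz and H\"older, the square of our sum is
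$$\ll M\sum_yr(y)\Big|\sum_\mu e(xy/\mu)\Big|\ll M^2\mathcal E^{1/4}(q\mathcal E)^{1/4}.$$
We have $r(0)\ll M$. For $y\ne0$, the pigeonhole principle gives $n\equiv yv$ with $n\in\cB(O(\sqrt{q/M}))$ and $v\in\cB(O(\sqrt{qM}))$. Then $z=n\mu\mu'-v(\mu+\mu')$ lies in $\fp$ and takes $O(M^{3/2}q^{-1/2})$ values. Also $(n\mu-v)(n\mu'-v)=nz+v^2$, which is non-zero modulo $\fp$. Hence $r(y)\ll M^{3/2+\eps}q^{-1/2}$, so $\mathcal E\ll M^{7/2+\eps}q^{-1/2}$, and the lemma follows.
\end{proof}

\section{Analytic properties of the family}
Fix $\psi$, of conductor $\ff$, and write $\xi=\psi\chi$. All sums and products over ideals are restricted to ideals prime to $\ff\fp$.

\subsection{Orthogonality}
For $t\in T$, let $\|t\|$ be the largest absolute value of the logarithms of the moduli of its coordinates, normalized to have norm one. For $W\in C_c^\infty(\widehat T)$, put $\check W(t)=\int W(\tau)\tau(t)\,d\tau$. This function and its derivatives are $O((1+\|t\|)^{-A})$.

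The units form a lattice in $T\times\F^\times$, and each pair $(\chi_\infty,\chi_\fp)$ which is trivial on them comes from $h$ characters $\chi$. With $d\tau$ suitably normalized, Poisson summation gives, for every function $\phi$ on $\F^\times$ and every fractional ideal $\fr$,
\begin{equation}\label{poi}
\frac1{h(q-1)}\sum_{\chi\in\cX_\fp}W(\chi_\infty)\Big(\sum_{y\in\F^\times}\phi(y)\overline{\chi_\fp}(y)\Big)\overline\chi(\fr)=\sum_{z:\,(z)=\fr}\check W(z)\phi(z).
\end{equation}
Fix a non-negative $w\in C_c^\infty(\widehat T)$ with $\int w=1$, and put
$$\E F=\frac1{h(q-1)}\sum_{\chi\text{ primitive}}w(\chi_\infty)F(\chi),\qquad\|F\|^2=\E|F|^2.$$
Only $O(1)$ imprimitive characters have $w(\chi_\infty)\ne0$.

For $\fr=\fa\fb^{-1}$ in lowest terms, put $H(\fr)=\N(\fa\fb)$. A \emph{polynomial of height $q^\lambda$} is a sum $\sum_{H(\fr)\le q^\lambda}c_\fr(\chi_\infty)\xi(\fr)$ in which $c_\fr$ and each of its derivatives are $O(\ell^{O(1)}H(\fr)^{-1/2+\eps})$ on the support of $w$. The power of $\ell$ is the same for all derivatives.
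\begin{lemma}\label{orth}
Let $\lambda<2$ be fixed and let $F$ be a polynomial of height $q^\lambda$. Then $\E F=\int wc_{\cO}+o(1)$.
\end{lemma}
\begin{proof}
Adding the imprimitive characters costs $O(q^{\lambda/2-1+\eps})$. Then \eqref{poi} gives a sum over $z\equiv1\bmod\fp$, and $z=1$ gives the main term.

Consider the $z\equiv1$ with $(z)=\fa\fb^{-1}$, $\N\fa\asymp N_1$, $\N\fb\asymp N_2$, whose image in $T$ lies in a given translate of $T_0$. They lie in a translate of a fixed compact subset of $(K\otimes\R)^\times$. If $z,z'$ are two distinct such elements, then $z/z'-1\in\fp(\fa'\fb)^{-1}$ has norm $\gg q/N_1N_2$. By packing, there are $O(1+N_1N_2/q)$ of them.

The terms with $H(\fr)>q^{1/2}$ therefore contribute $O(q^{-1/4+\eps}+q^{\lambda/2-1+\eps})$. If $H(\fr)\le q^{1/2}$ and $z\ne1$, then $|\N(z-1)|\ge q/\N\fb$ forces $\|z\|\gg\ell$. By the same count, these terms contribute $O(\ell^{-A})$.
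\end{proof}
In particular $\E1=1+o(1)$, and so $\#\cX_\fp^*(\Omega)\sim hq\operatorname{vol}(\Omega)$.

\subsection{The functional equation}
For primitive $\chi$, Hecke's functional equation (see \cite{Ta}) can be written as
$$L(\xi,\tfrac12+s)=\epsilon(\xi)q^{-s}\gamma(s,\xi_\infty)L(\overline\xi,\tfrac12-s),\qquad\epsilon(\xi)=\epsilon_0(\chi_\infty)\frac{\chi(\fc\ff\fd)}{q^{1/2}}\sum_{y\in\F^\times}\overline{\chi_\fp}(y)e(y).$$
Here $|\epsilon_0|=1$, $\epsilon(\overline\xi)=\overline{\epsilon(\xi)}$ and $\gamma(0,\cdot)=1$. The function $\gamma$ is holomorphic for $\Re s<1/2$. Both $\epsilon_0$ and $\gamma$ are smooth in $\chi_\infty$. On the support of $w$ their derivatives are bounded independently of $\fp$ (for $\epsilon_0$ because $\varpi$ is balanced), and those of $\gamma$ grow polynomially in vertical strips.

For each integral ideal $\fn$, fix a balanced generator $\nu$ of $\fn\fc_\fn$, where $\fc_\fn$ is a class representative. Thus $\nu\in\cB(O(\N\fn))$. Put $\Kl_1=e$ and $\Kl_2=\Kl$.
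\begin{lemma}\label{red}
Let $r\in\{1,2\}$ and let $W$ be smooth. Let $P_i=\sum_\fn\alpha_i(\fn)\xi(\fn)^{e_i}$, with $e_i=\pm1$, be at most four Dirichlet polynomials with $\prod_i\|\alpha_i\|_1\ll q^{1+\eps}$. Then
$$\E\Big[W(\chi_\infty)\epsilon(\xi)^r\prod_iP_i\Big]\ll q^{-1/3}+\sum_{u\in\cO^\times}(1+\|u\|)^{-A}\sup\Big|q^{-r/2}\sum_{(\nu_i)}\prod_i\alpha_i'(\nu_i)\Kl_r\Big(\rho u\prod_i\nu_i^{-e_i}\Big)\Big|.$$
In the supremum, $\rho$ lies in a fixed finite subset of $K^\times$, each $\nu_i$ runs over the chosen generators for the ideals $\fn_i$ in one class, and $|\alpha_i'(\nu_i)|=|\alpha_i(\fn_i)|$. The implied constant is linear in the bounds for finitely many derivatives of $W$.
\end{lemma}
\begin{proof}
Add the imprimitive characters, whose Gauss sums equal $-1$. Split each $P_i$ into ideal classes and apply \eqref{poi} with $\phi=\Kl_r$. The elements which occur are $z=\rho u\prod\nu_i^{-e_i}$, and $z/u$ stays in a fixed compact subset of $T$. Multiply the smooth weight by a cutoff to this subset and expand it in characters of $T$. This separates the variables at a cost $O((1+\|u\|)^{-A})$.
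\end{proof}

Write $j(\fn)=\log\N\fn/\ell$. For real $a,f\in C_c^\infty(\R)$, put
$$L[a]=\sum_\fn\frac{\xi(\fn)a(j(\fn))}{\N\fn^{1/2}},\qquad M[f]=\sum_\fm\frac{\mu(\fm)\xi(\fm)f(j(\fm))}{\N\fm^{1/2}},\qquad X(a,f)=L[a]M[f].$$
For $\Phi\in C_c^\infty(\R^r)$, let $\widehat\Phi(\omega)=\int\Phi(j)e^{\omega\cdot j}dj$. Then $\Phi(j)=\int\widehat\Phi(\omega)e^{-\omega\cdot j}d\omega$ along any vertical lines, where $d\omega$ includes the factor $(2\pi i)^{-r}$.
\begin{lemma}\label{fe}
Let $r\in\{1,2\}$, $\xi_i\in\{\xi,\overline\xi\}$ and $\lambda>0$. If $\Phi$ is supported on $\sum j_i\ge r-\lambda$, then $\sum_{(\fn_i)}\Phi((j(\fn_i))_i)\prod_i\xi_i(\fn_i)\N\fn_i^{-1/2}$ equals
$$\int_{\Re\omega_i=-1}\widehat\Phi(\omega)\sum_{\prod\N\fn_i\le q^{\lambda+\eps}}\ \prod_i\frac{\epsilon(\xi_i)e^{-\omega_i}\gamma(\omega_i/\ell,\xi_{i,\infty})\overline{\xi_i}(\fn_i)}{\N\fn_i^{1/2-\omega_i/\ell}}\,d\omega+O(q^{-A}).$$
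\end{lemma}
\begin{proof}
The sum is $\int\widehat\Phi(\omega)\prod_iL(\xi_i,1/2+\omega_i/\ell)\,d\omega$. Move to $\Re\omega_i=-B\ell$ with $B$ large, apply the functional equation, and expand. There $\widehat\Phi(\omega)e^{-\sum\omega_i}$ is $O(q^{B\lambda+1})$, with rapid decay, so the terms with $\prod\N\fn_i>q^{\lambda+\eps}$ are negligible. Move the remaining finite sum back to $\Re\omega_i=-1$.
\end{proof}
Fix $a_*$ equal to $1$ on $[-\frac1{20},\frac{21}{20}]$ and supported in $[-\frac1{10},\frac{11}{10}]$. Replacing $a_*$ by $1$ on the negative axis does not change $L[a_*]$, and gives its transform a pole of residue $1$ at $0$. The same contour shift then shows that
\begin{equation}\label{La}L[a_*]=L(\xi,1/2)+O(q^{-A}).\end{equation}

\section{Mollified moments}
\subsection{Second moments}
Define the positive semi-definite form
$$\cQ(a_1,f_1;a_2,f_2)=(a_1f_1a_2f_2)(0)+\int_0^\infty\!\!\int_0^1\prod_{i=1}^2\big(f_i'(u)a_i(j)-f_i(u)a_i'(j)\big)\,dj\,du.$$
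\begin{thm}\label{mom}
Fix real $a_i,f_i\in C_c^\infty(\R)$ for $i=1,2$, and consider the formulas
\begin{align}
\E\big[X(a_1,f_1)\overline{X(a_2,f_2)}\big]&=\cQ(a_1,f_1;a_2,f_2)+o(1),\label{herm}\\
\E\big[X(a_1,f_1)X(a_2,f_2)\big]&=(a_1f_1a_2f_2)(0)+o(1).\label{hol}
\end{align}
\begin{enumerate}
\item Both hold if $f_i$ is supported in $(-\infty,\theta_i]$, where $\theta_i\geq0$ and $\theta_1+\theta_2<1$.
\item Let $0<\kappa\le1/200$ and let both $f_i$ be supported in $[\frac12-\kappa,\frac12+\kappa]$. Then \eqref{herm} holds if both $a_i$ vanish on $[\frac12-5\kappa,\frac12+5\kappa]$.
\item For $f_i$ as in (2), \eqref{hol} holds if $a_1$ is supported in $(-\infty,1/50]$.
\end{enumerate}
\end{thm}
\begin{proof}
On the left of \eqref{herm} and \eqref{hol}, we may replace $a_1(j_1)a_2(j_2)$ by a general $\Phi\in C_c^\infty(\R^2)$. Put $\Psi=f_1(u_1)f_2(u_2)\Phi(j_1,j_2)$ and $D_i=\partial_{u_i}-\partial_{j_i}$. Let $f_i$ be supported in $(-\infty,\theta_i]$, and let $\lambda>0$ satisfy $\lambda+\theta_1+\theta_2<2$. We claim that if $\Phi$ is supported on $j_1+j_2\le\lambda$, or on $j_1+j_2\ge2-\lambda$, then the left side of \eqref{herm} tends to
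\begin{equation}\label{diag}\Psi(0)+\int_0^\infty\!\!\int_0^1(D_1D_2\Psi)\big|_{u_i=u,\,j_i=j}\,dj\,du.\end{equation}

In the first case, Lemma \ref{orth} leaves the terms with $\fm_1\fn_1=\fm_2\fn_2$. We evaluate them as is usual for smooth sieve weights (compare \cite{Po}). Their sum is the integral, over $\Re z_i=\Re\omega_i=1$, of $\widehat{f_1}(z_1)\widehat{f_2}(z_2)\widehat\Phi(\omega)$ times
$$\mathcal A\cdot\frac{\zeta_K(1+\frac{z_1+z_2}\ell)\,\zeta_K(1+\frac{\omega_1+\omega_2}\ell)}{\zeta_K(1+\frac{z_1+\omega_2}\ell)\,\zeta_K(1+\frac{z_2+\omega_1}\ell)}.$$
Here $\mathcal A$ is a bounded, uniformly convergent Euler product whose factors all equal $1$ at the origin. This expression grows at most polynomially, uniformly in $q$: use the pole of $\zeta_K$ for small imaginary parts, and $|\zeta_K|^{\pm1}\ll\ell$ otherwise. It tends pointwise to
$$\frac{(z_1+\omega_2)(z_2+\omega_1)}{(z_1+z_2)(\omega_1+\omega_2)}=1+\frac{(z_1-\omega_1)(z_2-\omega_2)}{(z_1+z_2)(\omega_1+\omega_2)}.$$
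Using $1/s=\int_0^\infty e^{-st}dt$ twice, we get \eqref{diag} with $j$ integrated over $[0,\infty)$. The range $j>1$ contributes nothing.

In the second case we first apply Lemma \ref{fe}, and the root numbers cancel. Lemma \ref{orth} leaves the same Euler product with $(\omega_1,\omega_2)$ replaced by $(-\omega_2,-\omega_1)$, where now $\Re\omega_i=-1$. As $\gamma(\omega_i/\ell,\cdot)\to1$, the limiting kernel is
$$\frac{(z_1-\omega_1)(z_2-\omega_2)}{z_1+z_2}\cdot\frac{e^{-\omega_1-\omega_2}}{-\omega_1-\omega_2}.$$
The last factor is $\int_{-\infty}^1e^{-(\omega_1+\omega_2)j}dj$. Since $\Psi(0)=0$ and $j<0$ contributes nothing, we get \eqref{diag} again.

(1) Choose $0<\kappa<1/10$ with $\theta_1+\theta_2\le1-3\kappa$. Split $a_1a_2$ smoothly into a piece supported on $j_1+j_2\le1+2\kappa$ and a piece supported on $j_1+j_2\ge1+\kappa$. The claim applies to both, and gives \eqref{herm}.

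In \eqref{hol}, the first piece gives the main term by Lemma \ref{orth}. By Lemma \ref{fe}, the second is an integral of expressions
$$\E\Big[W(\chi_\infty)\epsilon(\xi)^2\sum_{\N\fn\le q^{1-\kappa+\eps}}\alpha(\fn)\overline\xi(\fn)\sum_{\N\fm\le q^{1-3\kappa}}\beta(\fm)\xi(\fm)\Big],\qquad\|\alpha\|_2,\|\beta\|_2\ll\ell^{O(1)}.$$
These save a power of $q$ by Lemma \ref{red} and Theorem \ref{bil}.

(2) Write $a_i=a_i^-+a_i^+$, with supports to the left and to the right of $1/2$. The claim, with $\lambda=1-10\kappa$, covers $a_1^-a_2^-$ and $a_1^+a_2^+$. The form $\cQ$ vanishes on the mixed terms. By symmetry it remains to show that $\E[\overline{X(a_1^-,f_1)}X(a_2^+,f_2)]=o(1)$.

Regard $X(a_1^-,f_1)$ as one Dirichlet polynomial, of length $q^{1-4\kappa}$, whose coefficients have $2$-norm $\ell^{O(1)}$. Apply Lemma \ref{fe} to $L[a_2^+]$, and split the dual sum and $M[f_2]$ dyadically. Lemma \ref{red} with $r=1$ then produces the sums of Lemma \ref{tri}, with $\rho u$ in place of $\rho$. We use the second bound of that lemma when $\|u\|\le\kappa\ell/20d$, and the first otherwise. The total is $O(\ell^{-A})$.

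(3) Split $a_2$ into pieces supported on $j\le24/25$ and on $j\ge47/50$. The first gives a polynomial of height $q^{1.99}$ with no constant term, so Lemma \ref{orth} applies. For the second, apply Lemmas \ref{fe} and \ref{red}. Sum trivially over the two variables coming from $L[a_1]$ and the dual sum, whose norms are $O(q^{1/50})$ and $O(q^{3/50+\eps})$. Apply Lemma \ref{inv} to the two mollifier variables. This gives
$$\ll q^{-1/2}\cdot q^{1/25+\eps}\cdot q^{-1/2+\kappa}\cdot q^{\frac{15}8(\frac12+\kappa)}\ll q^{-1/200}.\qedhere$$
\end{proof}

\subsection{A first absolute moment}
Theorem \ref{mom}(2) omits the terms of $L$ with norm near $q^{1/2}$. At the scale of the next theorem, $\cQ$ predicts that they have $L^2$ norm of order $1$. We show that their $L^1$ norm is small. The mechanism is the one discovered by Harper \cite{Ha1,Ha2} for low moments of random multiplicative functions and character sums. The truncated exponentials are used as in Radziwi\l\l--Soundararajan \cite{RS}.

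\begin{thm}\label{chaos}
Fix real $G^+,G^-\in C_c^\infty(\R)$ and put $g^\pm(t)=G^\pm((t-\frac12)/\eta)$. Then for small $\eta>0$,
$$\limsup_{q\to\infty}\E\big|X(g^+,g^-)\big|\le\sigma(\eta),$$
where $\sigma$ depends only on $K$ and $G^\pm$, and $\sigma(\eta)\to0$ as $\eta\to0$.
\end{thm}
\begin{proof}
Put $P^+=L[g^+]$, $P^-=M[g^-]$ and $x=q^\eta$. Unless indicated, implied constants depend only on $K$ and $G^\pm$.

\emph{Step 1: weights.} Let $e_k(t)=\sum_{i\le k}t^i/i!$. For even $k$, the derivative of $e_k(t)e_k(-t)$ is $t^k(e_k(t)-e_k(-t))/k!$, which has the sign of $t$. Hence $e_k(t)e_k(-t)\ge1$ and $e_k>0$. For $i\geq1$ let $I_i$ be the set of primes with $x^{e^{-i}}<\N\fl\le x^{e^{1-i}}$, and put
$$R_i=2\Re\sum_{\fl\in I_i}\frac{\xi(\fl)}{\N\fl^{1/2}},\qquad v^\pm=\prod_{i\ge1}e_{2i}(\mp R_i).$$
Then $v^\pm$ are positive polynomials of height $q^{O(\eta)}$, and $v^+v^-\ge1$.

Let $b,n$ be large integers and put $y=x^{e^n}$. Define
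$$Z_k(t)=\Re\sum_{x<\N\fl\le x^{e^k}}\frac{\xi(\fl)}{\N\fl^{1/2+it/\log x}}.$$
Let $Z$ be the vector of the $Z_k(t)$ with $1\le k\le n$ and $t\in e^{-k}\Z\cap[-b,b]$. Let $\Theta=\Theta(Z)\in[0,1]$ be a Lipschitz function which is $0$ when $\max_{k,t}(Z_k(t)-k-\log k)\le b$, and $1$ when this maximum is at least $b+1$. Write $J^\pm(\Psi)=\E[|P^\pm|^2v^\pm\Psi(Z)]$. By Cauchy--Schwarz,
\begin{equation}\label{cs}\E|P^+P^-|\le\big(J^+(1)J^-(\Theta)\big)^{1/2}+\big(J^+(1-\Theta)J^-(1)\big)^{1/2}.\end{equation}

\emph{Step 2: the random model.} Let $\Psi$ be a non-negative polynomial, and let $\eta$ be small in terms of $n$ and $\deg\Psi$. By Lemma \ref{orth}, we may compute $J^\pm(\Psi)$, up to $o(1)$, as if the $\xi(\fl)$ were independent and uniform on the unit circle. Write $\mathbf E$ for this expectation. Put $F_\fl(\omega)=(1-\xi(\fl)\N\fl^{-1/2-\omega/\log x})^{-1}$.

We have $|e_{2i}(t)-e^t|\le4^{-i}e^{3|t|}$ and $\sum_{\fl\in I_i}1/\N\fl\ll1$. So for $|\Re\omega|\le1$, expanding prime by prime gives
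$$\mathbf E\Big[e_{2i}(\mp R_i)\prod_{\fl\in I_i}|F_\fl(\omega)|^{\pm2}\Big]\le1+O\Big(\min(1,|\omega|e^{-i})+4^{-i}+\sum_{\fl\in I_i}\N\fl^{-3/2}\Big).$$
Multiplying over $i$, we obtain
\begin{equation}\label{small}\mathbf E\Big[v^\pm\prod_{\N\fl\le x}|F_\fl(\omega)|^{\pm2}\Big]\ll(1+|\omega|)^{O(1)}.\end{equation}

Now condition on the primes of norm at most $y$. The conditional mean of $|P^\pm|^2$ is at most
$$\sum_{\fr}\frac1{\N\fr}\Big|\Gamma\Big(\frac{j(\fr)-1/2}\eta\Big)\Big|^2,\qquad \Gamma(t)=\int\widehat{G^\pm}(\omega)\prod_{\N\fl\le y}F_\fl(\omega)^{\pm1}e^{-\omega t}\,d\omega,$$
where $\fr$ runs over integral ideals with no prime factor of norm at most $y$. For $\fr=\cO$ we integrate along $\Re\omega=-e^{-n}$, which gains a factor $\exp(-e^{-n}/\eta)$.

By the upper bound sieve, there are $O(N/\log y)$ other ideals $\fr$ of norm at most $N$. So those for which the argument of $\Gamma$ lies in a given unit interval satisfy $\sum1/\N\fr\ll e^{-n}$. By the Sobolev inequality and Plancherel, the ideals $\fr\neq\cO$ contribute
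$$\ll e^{-n}\int_\R(|\Gamma|^2+|\Gamma'|^2)\ll e^{-n}\int_\R(1+\tau^2)|\widehat{G^\pm}(i\tau)|^2\prod_{\N\fl\le y}|F_\fl(i\tau)|^{\pm2}\,d\tau.$$
The product $\prod_{x<\N\fl\le y}|F_\fl(i\tau)|^{\pm2}$ has mean $\asymp e^n$. Let $\mathbf E_\tau^\pm$ be the expectation for the probability measure with density proportional to it. By \eqref{small} and independence,
\begin{equation}\label{tilt}J^\pm(\Psi)\ll\int_\R\mathbf E^\pm_\tau[\Psi(Z)]\frac{d\tau}{1+\tau^2}+O_{b,n,\Psi}\big(\exp(-e^{-n}/\eta)\big)+o(1).\end{equation}

\emph{Step 3: the tilted measures.} Under $\mathbf E_\tau^\pm$ the $\xi(\fl)$ remain independent. For $x<\N\fl\le y$ they have mean $\pm\N\fl^{-1/2+i\tau/\log x}+O(1/\N\fl)$, and $\xi(\fl)^2$ has mean $O(1/\N\fl)$. Hence each exponential moment of $Z$ is bounded uniformly in $\tau$, $\eta$ and large $q$. By the central limit theorem and the prime ideal theorem, the $Z_k(t)$ converge as $q\to\infty$ to a Gaussian family, with means and covariances
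$$\pm\int_1^{e^k}\cos((t-\tau)r)\frac{dr}r\qquad\text{and}\qquad\frac12\int_1^{e^{\min(k,k')}}\cos((t-t')r)\frac{dr}r.$$

For the sign $-$, the means are bounded above by an absolute constant, and $Z_k(t)$ has variance $k/2$. The union bound gives, in the limit,
$$\mathbf E_\tau^-[\Theta]\ll\sum_{k\geq1}be^k\exp\big(-(k+\log k+b-O(1))^2/k\big)\ll be^{-2b}.$$
For the sign $+$ and $|\tau|\le b-1$, choose $t_k\in e^{-k}\Z$ within $e^{-k}$ of $\tau$. In the limit, $Z_k(\tau)-k$ is a centred Gaussian random walk, and $Z_k(t_k)-Z_k(\tau)$ is Gaussian with bounded mean and variance. By the law of the iterated logarithm and Borel--Cantelli, $\sup_k(Z_k(t_k)-k-\log k)=\infty$ almost surely. So the limit of $\mathbf E^+_\tau[1-\Theta]$ tends to $0$ as $n\to\infty$.

Given $\eps>0$, we can thus choose $b$, and then $n$, so that the limit of the integral in \eqref{tilt} is at most $\eps$, both for $\Theta$ with the sign $-$ and for $1-\Theta$ with the sign $+$.

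\emph{Step 4: polynomial majorants.} Let $\Theta_0$ be $\Theta$ or $1-\Theta$. By convolution, there is a smooth $\Theta_1$ with $\Theta_0\le\Theta_1\le\Theta_0+\eps$ whose Fourier transform is supported in a ball, of radius $B$ say. By Bernstein's inequality, its $m$th directional derivatives are at most $2B^m$. For even $m$, add $2(B|Z|)^m/m!$ to its Taylor polynomial of degree $m-1$. This gives a polynomial $\Psi$ with
$$\Theta_0\le\Psi\le\Theta_0+\eps+2^{2-m}e^{2B|Z|}.$$
Choose $m$ large, then let $\eta$ be small enough, and apply \eqref{tilt}. We get $\limsup J^-(\Theta)\ll\eps$ and $\limsup J^+(1-\Theta)\ll\eps$, while $\limsup J^\pm(1)\ll1$. By \eqref{cs}, $\limsup\E|P^+P^-|\ll\eps^{1/2}$. None of these choices depends on $\psi$ or $w$.
\end{proof}

\section{Applications to non-vanishing}
\subsection{More than one half}
\begin{proof}[Proof of Theorem \ref{main}]
Let $I$ be the indicator function of $L(\xi,1/2)\ne0$, and pass to a sequence of primes along which $\E I\to\frac12+\Delta$. It suffices to show that $\Delta\ge c(K)$, since $w$ may approximate the normalized indicator function of $\Omega$.

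\emph{Test functions.} Put $C=2000$. Fix $G^-\in C_c^\infty((-C,1))$ with $G^-(0)=1$ and $\int((G^-)')^2\le1+2/C$. This is possible because the piecewise linear function gives $1+1/C$. Fix a smooth $G^+$ with values in $[0,1]$, equal to $1$ on $[-5C,5C]$ and supported in $[-6C,6C]$. Fix $a_0\in C_c^\infty(\R)$ with values in $[0,1]$, equal to $1$ on $[0,1/100]$ and supported in $(-\infty,1/50]$. Let $\eta>0$ be small and put $\kappa=C\eta\le1/200$. Let $g^\pm$ be as in Theorem \ref{chaos}, and put $a=a_*-g^+$.

For $u\geq0$ let $f(u)=\max(0,1-2u)$. Let $f_2$ equal $f$ for $u\ge\frac12-\eta$, vanish for $u\le\frac12-C\eta$, and be linear in between. Put $f_1=f-f_2$. Then
$$\int_0^\infty (f')^2=2,\qquad\int_0^\infty (f_2')^2\le4\eta(1+2/C).$$
Replace $f_1,f_2$ by smooth compactly supported functions which are close to them in $H^1(0,\infty)$, with $f_1(0)=1$, with $f_1$ supported in $(-\infty,\frac12-\eta]$, and with $f_2$ supported in $[\frac12-C\eta,\frac12)$. Below, $o(1)$ refers to letting $q\to\infty$ and then letting the error of this approximation tend to $0$, with $\eta$ fixed. The constants in $O(\cdot)$ are absolute.

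Put $X_i=L(\xi,1/2)M[f_i]$ and $X=X_1+X_2$. By \eqref{La} we may identify $X_i$ with $X(a_*,f_i)$. Lemma \ref{orth} and Theorem \ref{mom}(1) give
$$\E X=1+o(1),\qquad\E X^2=1+o(1),\qquad\E|X|^2=3+o(1).$$
Since $IX=X$, it follows that
\begin{equation}\label{tight}\big\|I-\tfrac14(X+\overline X)\big\|^2=\Delta+o(1).\end{equation}
In particular $\Delta\geq0$.

We test \eqref{tight} against $Y=X(a,g^-)$. By Lemma \ref{orth} we have $\E Y=o(1)$, and by Theorem \ref{mom}(2) we have $\|Y\|\ll\eta^{-1/2}$. Where $I=0$, equation \eqref{La} gives $Y=-X(g^+,g^-)+O(q^{-A})$. Hence $|\E[(1-I)Y]|\le\sigma(\eta)+o(1)$ by Theorem \ref{chaos}. With \eqref{tight}, this gives
\begin{equation}\label{test}\tfrac14\big|\E[Y\overline X]+\E[YX]\big|\le\sigma(\eta)+O\big(\sqrt{\Delta/\eta}\big)+o(1).\end{equation}

\emph{The first term.} Write $X=X_1+X(a,f_2)+X(g^+,f_2)$. The inner products of $Y$ with the first two summands are given by $\cQ$, by parts (1) and (2) of Theorem \ref{mom} respectively. By part (1), the third summand has norm $O(\eta)+o(1)$. So by Cauchy--Schwarz, its inner product with $Y$ and the corresponding value of $\cQ$ are both $O(\eta^{1/2})+o(1)$. As $a(0)=a(1)$ and $g^-(\frac12)=1$, we get
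$$\E[Y\overline X]=\int_0^1a\cdot\int_0^\infty(g^-)'f'+O(\eta^{1/2})+o(1)=-2+O(\eta^{1/2})+o(1).$$

\emph{The second term.} Part (1) of Theorem \ref{mom} gives $\E[YX_1]=o(1)$, and part (3) gives $\E[X(a_0,g^-)X_2]=o(1)$. Therefore
$$|\E[YX]|\le\|X(a-a_0,g^-)\|\,\|X_2\|+o(1).$$
We have $\int_0^1(a-a_0)^2\le0.99$. So parts (2) and (1) give
$$\|X(a-a_0,g^-)\|^2\le\frac{0.99(1+2/C)}\eta+O(1),\qquad\|X_2\|^2\le4\eta(1+2/C)+o(1).$$
Since $2(1+2/C)\sqrt{0.99}<1.992$, we get $|\E[YX]|\le1.992+O(\eta)+o(1)$.

Inserting both estimates into \eqref{test} yields
$$0.002\le\sigma(\eta)+O(\eta^{1/2})+O\big(\sqrt{\Delta/\eta}\big).$$
Fix $\eta$, depending only on $K$, so that the first two terms on the right add up to at most $0.001$. Then $\Delta\gg\eta$, which completes the proof.
\end{proof}

\subsection{Weak simultaneous non-vanishing}
\begin{proof}[Proof of Theorem \ref{wide}]
By compactness we may assume that $\chi_\infty$ lies in a small neighbourhood of a point $\tau_1\cdots\tau_m$ with $\tau_i\in\Omega$. Choose a small window $\Omega_1\subset\Omega$ around $\tau_1$. Choose a window $\Omega_2\subset\Omega$ which contains the closure of $\tau_1\tau_2\Omega_1^{-1}$ and has volume at most $(1+c)\operatorname{vol}(\Omega_1)$.

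By Theorem \ref{main}, there are $\gg q^{m-2}$ choices of primitive $\chi_3,\dots,\chi_m$ with $L(\psi_i\chi_i,1/2)\ne0$ and with $\chi_{i,\infty}$ in given small windows around $\tau_i$. If these windows and the neighbourhood are small enough, then for each such choice the map
$$\chi_1\mapsto\chi_2=\chi\,\overline{\chi_1\chi_3\cdots\chi_m}$$
sends all but $O(1)$ elements of $\cX_\fp^*(\Omega_1)$ injectively into $\cX^*_\fp(\Omega_2)$. By Theorem \ref{main} again, the proportion of $\chi_1$ with $L(\psi_1\chi_1,1/2)L(\psi_2\chi_2,1/2)=0$ is at most $(\frac12-c)(2+c)+o(1)\le1-c$. This leaves $\gg q$ choices of $\chi_1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} R. Balasubramanian and V. K. Murty. Zeros of Dirichlet $L$-functions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 25, 1992.
\bibitem{BP} V. Blomer and A. Pascadi. Bilinear forms with Kloosterman sums via quadratic characters. arXiv:2607.24311.
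\bibitem{BPRZ} H. M. Bui, K. Pratt, N. Robles and A. Zaharescu. Breaking the $\frac12$-barrier for the twisted second moment of Dirichlet $L$-functions. \emph{Adv. Math.}, 370, 2020.
\bibitem{De} P. Deligne. La conjecture de Weil II. \emph{Publ. Math. IH\'ES}, 52, 1980.
\bibitem{DPR} S. Drappeau, K. Pratt and M. Radziwi\l\l. One-level density estimates for Dirichlet $L$-functions with extended support. \emph{Algebra Number Theory}, 17, 2023.
\bibitem{DP} B. Durkan and A. Pearce-Crump. Central non-vanishing of Dirichlet $L$-functions. arXiv:2609.06167.
\bibitem{GZ} P. Gao and L. Zhao. Moments and one level density of certain unitary families of Hecke $L$-functions. arXiv:1808.01710.
\bibitem{Ha1} A. J. Harper. Moments of random multiplicative functions, I. \emph{Forum Math. Pi}, 8, 2020.
\bibitem{Ha2} A. J. Harper. The typical size of character and zeta sums is $o(\sqrt x)$. arXiv:2301.04390.
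\bibitem{HB} D. R. Heath-Brown. Almost-primes in arithmetic progressions and short intervals. \emph{Math. Proc. Cambridge Philos. Soc.}, 83, 1978.
\bibitem{HR} C. P. Hughes and Z. Rudnick. Linear statistics of low-lying zeros of $L$-functions. \emph{Q. J. Math.}, 54, 2003.
\bibitem{IS} H. Iwaniec and P. Sarnak. Dirichlet $L$-functions at the central point. In \emph{Number theory in progress}, vol. 2. de Gruyter, 1999.
\bibitem{Ka} N. M. Katz. \emph{Gauss sums, Kloosterman sums, and monodromy groups}. Princeton University Press, 1988.
\bibitem{Ka2} N. M. Katz. Sums of Betti numbers in arbitrary characteristic. \emph{Finite Fields Appl.}, 7, 2001.
\bibitem{KMN} R. Khan, D. Mili\'cevi\'c and H. T. Ngo. Nonvanishing of Dirichlet $L$-functions, II. \emph{Math. Z.}, 300, 2022.
\bibitem{MV} P. Michel and J. VanderKam. Non-vanishing of high derivatives of Dirichlet $L$-functions at the central point. \emph{J. Number Theory}, 81, 2000.
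\bibitem{No} A. C. Nordentoft. Wide moments of $L$-functions II: Dirichlet $L$-functions. arXiv preprint, 2021.
\bibitem{Pa} A. Pascadi. Non-abelian amplification and bilinear forms with Kloosterman sums. arXiv:2511.08445.
\bibitem{Pi} G. Pisier. An inequality for $p$-orthogonal sums in non-commutative $L_p$. \emph{Illinois J. Math.}, 44, 2000.
\bibitem{Po} D. H. J. Polymath. Variants of the Selberg sieve, and bounded intervals containing many primes. \emph{Res. Math. Sci.}, 1, 2014.
\bibitem{Pr} K. Pratt. Average non-vanishing of Dirichlet $L$-functions at the central point. \emph{Algebra Number Theory}, 13, 2019.
\bibitem{RS} M. Radziwi\l\l{} and K. Soundararajan. Moments and distribution of central $L$-values of quadratic twists of elliptic curves. \emph{Invent. Math.}, 202, 2015.
\bibitem{SX} P. Sarnak and X. Xue. Bounds for multiplicities of automorphic representations. \emph{Duke Math. J.}, 64, 1991.
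\bibitem{Ta} J. Tate. Number theoretic background. In \emph{Automorphic forms, representations and $L$-functions}, part 2. Amer. Math. Soc., 1979.
\bibitem{YZ} T. Ye and X. Zhuang. Nonvanishing of ray class $L$-functions. arXiv:2609.18220.
\end{thebibliography}
\end{document}
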